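# Optimal-space ℓ₂ frequency estimation in arbitrary-order streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a one-pass algorithm that estimates every frequency of an insertion-only stream to within $\varepsilon\|f\|_2$ and never overestimates. For universe size $n$ and polynomial stream length, it uses $O(\varepsilon^{-2}\log n)$ bits whenever $\varepsilon\ge n^{-O(1/(\log\log n)^3)}$. This is optimal, even for two-sided error, and settles the space complexity of $\ell_2$ heavy hitters in this range. For smaller $\varepsilon$ the bound grows by a factor of at most $O((\log\log n)^3)$. The best previous bound, that of BPTree, is $O(\varepsilon^{-2}\log(1/\varepsilon)\log n)$.

## 1. Introduction

A stream $a_1,\dots,a_m\in[n]$ has frequency vector $f$, where $f_y$ is the number of occurrences of $y$. We know a bound $N\ge\max(n,m,16)$. The stream and its order are arbitrary but fixed in advance. An algorithm may toss fresh coins, and every random bit it remembers counts towards its space.

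The *$\ell_2$ frequency estimation* problem asks for $\hat f$ with $\|f-\hat f\|_\infty\le\varepsilon\|f\|_2$. Together with an AMS estimate of $\|f\|_2$ [1], and after rescaling $\varepsilon$, this solves *$\ell_2$ heavy hitters*: report every $y$ with $f_y\ge\varepsilon\|f\|_2$ and none with $f_y\le\varepsilon\|f\|_2/2$.

For the $\ell_1$ norm, the Misra–Gries algorithm [9] has one-sided error and uses about as much space as its output. Indyk, Narayanan and Woodruff [7] asked whether one-sided error can be combined with the $\ell_2$ guarantee in small space. They proved that never underestimating requires $\Omega(\min(n,\sqrt n/\varepsilon))$ bits, and that a linear sketch that never overestimates needs that many rows. This leaves insertion-only algorithms that never overestimate. Their optimal space was unknown, and so was the optimal space with two-sided error.

### Previous results

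For constant failure probability and $N=\mathrm{poly}(n)$, the known bounds for heavy hitters are as follows.

| Source | Bits | Restrictions |
|---|---|---|
| CountSketch [5] | $O(\varepsilon^{-2}\log^2 n)$ | none |
| CountSieve [2] | $O(\varepsilon^{-2}\log\frac1\varepsilon\,\log n\log\log n)$ | none |
| BPTree [3] | $O(\varepsilon^{-2}\log\frac1\varepsilon\,\log n)$ | none |
| Braverman, Garg, Woodruff [4] | $O(\varepsilon^{-2}\log n)$ | random order; $\varepsilon^{-2}=O(2^{\sqrt{\log n}})$ |
| Velusamy, Yu [11] | $O(\varepsilon^{-2}\log n)$ | heavy hitters randomly placed; $\lVert f\rVert_2$ known; random oracle; $\varepsilon^{-2}=O(2^{\sqrt{\log n}})$ |

With failure probability $\delta$, BPTree uses $O(\varepsilon^{-2}\log\frac1{\varepsilon\delta}\log N)$ bits. Kamath, Price and Woodruff [8] proved a lower bound of $\Omega(\min(\sqrt n/\varepsilon,\ \varepsilon^{-2}\log\frac1\delta))$ bits for $\varepsilon>n^{-1/2}$.

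### New results

**Theorem 1.** For $\varepsilon,\delta\in(0,1/3]$ there is a one-pass algorithm that uses, in the worst case,
$$O\Big(\varepsilon^{-2}\log N+\log\tfrac1{\varepsilon\delta}\cdot\big(\varepsilon^{-2}(\log\log N)^3+\log N\big)\Big)$$
bits. It outputs a vector $\hat f$, as a list of nonzero entries, such that $0\le\hat f\le f$ always and $\|f-\hat f\|_\infty\le\varepsilon\|f\|_2$ with probability at least $1-\delta$.

**Corollary 2.** Let $N=\mathrm{poly}(n)$, let $\delta\le 1/3$ be constant, and let $n^{-O(1/(\log\log n)^3)}\le\varepsilon\le1/3$. The space complexity of $\ell_2$ frequency estimation is $\Theta(\varepsilon^{-2}\log n)$ bits, whether or not overestimation is allowed. The same bound holds for $\ell_2$ heavy hitters.

The lower bound in the corollary is the standard one. A solution to either problem recovers an arbitrary set of $\lfloor1/(5\varepsilon^2)\rfloor$ items inserted once each.

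Theorem 1 removes the order, known-norm and random-oracle assumptions of [11] and widens the range of $\varepsilon$. For $\varepsilon=n^{-\Theta(1)}$ it improves $O(\varepsilon^{-2}\log^2n)$ to $O(\varepsilon^{-2}\log n(\log\log n)^3)$. For $\varepsilon^{-2}\ge\log n$ and $\log n\le\log\frac1\delta\le\varepsilon\sqrt n$, it reduces the gap to the lower bound of [8] from $\log n$ to $(\log\log n)^3$.

We do not determine whether the $(\log\log n)^3$ factor can be removed for polynomially small $\varepsilon$. Our error is relative to $\|f\|_2$, rather than to the tail norm as in [3, 5]. We have not optimized constants or running time.

### Method

BPTree uses $\log(1/\varepsilon)$ independent rows of $\varepsilon^{-2}$ words. We keep the rows but spend only $(\log\log N)^3$ bits in place of each word.

We build on the sample-and-check framework of [4, 11]. Velusamy and Yu describe a candidate by a short fingerprint and a coarse dyadic sampling time, and they share a full-length register among many candidates. We use these devices too. Exact counting after admission and time-out rules go back to [6, 10].

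The algorithms of [4, 11] need the heavy item to arrive at a known, steady rate. Three new ingredients remove this need.

1. A one-word *clock* measures time by the second moments of intervals of the stream.
2. A matching of occurrences to clock ticks lets us sample an item with the right probability, however bursty it is.
3. An *eviction rule* makes a candidate compete only with candidates of similar arrival rate and at least comparable age. Covering arguments of Hardy–Littlewood type show that the heavy item survives in every order.

## 2. Preliminaries and the main proposition

Logarithms are base 2. Let $\lambda=O(\log N)$ be a power of 4 that is at least $\log N$ and at least a sufficiently large absolute constant. All implied constants are absolute.

Write $f^{(t)}$ for the frequency vector of the first $t$ positions, $F_2=\|f\|_2^2$, and $F_2(u..t)$ for the second moment of $a_u,\dots,a_t$. The second moments of disjoint substreams sum to at most $F_2$.

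All our hash functions are $O(1)$-wise independent and have $O(\lambda)$-bit seeds. A 4-wise independent sign vector $\sigma$ satisfies $\mathbb E\langle\sigma,v\rangle^2=\|v\|_2^2$ and $\mathbb E\langle\sigma,v\rangle^4\le3\|v\|_2^4$. The Paley–Zygmund inequality and [3, Theorem 1] give, respectively,
$$\Pr\big[|\langle\sigma,v\rangle|\ge\|v\|_2/2\big]\ge\tfrac3{16},\qquad \mathbb E\max_{u\le t}|\langle\sigma,f^{(u)}\rangle|\le23\|f^{(t)}\|_2.\tag{1}$$

The core of the paper is the following statement.

**Proposition 3 (detector).** Let $H\le N$ be a power of two and let $1\le K\le\lambda$. There is an algorithm using $O(\lambda+K\log^3\lambda)$ bits that may *flag* the item it has just read, with the following properties on every stream.

* **(a)** If the $H$-th occurrence of $x$ is at position $t$ and $F_2(1..t)\le KH^2$, then $x$ is flagged at or before position $t$ with probability at least $1/16$.
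* **(b)** If $f_y<2^{-16}H$, then $y$ is ever flagged with probability at most $\lambda^{-2}f_y^2F_2/H^4$.

## 3. Proof of Theorem 1 from Proposition 3

We may assume $\varepsilon^{-2}\le n$, since otherwise we can store $f$. We may also assume $\delta\ge2^{-\lambda}$. For smaller $\delta$, run $\lceil\log(1/\delta)/\lambda\rceil$ independent copies with failure probability $2^{-\lambda}$ and take the coordinatewise maximum. This stays within the claimed space.

Let $\eta$ be the power of two in $(2^{-15}\varepsilon,2^{-14}\varepsilon]$. For a large constant $C$, and a constant $C'$ that is large in terms of $C$, put
$$k=\eta^{-2},\quad L=\lceil C\log(k/\delta)\rceil,\quad K=\min(\lambda,32k),\quad B=32k/K,\quad q=\lceil C'k/L\rceil.$$
Note that $L=O(\lambda)$.

**Epochs.** For $L$ independent sign vectors $\sigma$, maintain $\max_{u\le t}|\langle\sigma,f^{(u)}\rangle|$. Let $R_t$ be twice the $\lceil L/8\rceil$-th largest of these values, rounded up to a power of two. Then $R_t$ is nondecreasing. By (1), Markov's inequality and a Chernoff bound, for each fixed $t$,
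$$\|f^{(t)}\|_2\le R_t\le1472\|f^{(t)}\|_2\quad\text{with probability }1-e^{-\Omega(L)}.$$

Let $t_i$ be the first time at which $\|f^{(t)}\|_2\ge2^{i-1}\varepsilon\|f\|_2$, for those $i\ge0$ for which it exists. Take a union bound over these $O(\log k)$ times and time $m$. With probability at least $1-\delta/2$,
$$R_m\le1472\|f\|_2\quad\text{and}\quad\|f^{(t)}\|_2\le2R_t\ \text{ for all }t\ge t_0.\tag{2}$$
Fix such an outcome. An *epoch* is a maximal run of positions with the same value $R_t=R$. It is *relevant* if it ends at or after $t_0$. There are $O(\log k)$ relevant epochs.

**Algorithm.** Keep a table of items with counters. An arriving item that is in the table has its counter incremented. At the start of an epoch, keep only the $4k$ largest counters, set $H=\max(1,\eta R)$, and replace the previous rows by $L$ fresh independent *rows*.

A row hashes items pairwise independently into $B$ buckets and runs a detector with parameters $H,K$ in each bucket. Every element is fed to every row. When a row flags an item that is not in the table, it inserts the item with counter 1, provided the row has made fewer than $2q$ insertions in this epoch. The output is the final table.

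Clearly $0\le\hat f\le f$. The table has $O(k+L)$ entries, and $B\lambda\le\lambda+32k$. The space is therefore
$$O\big((k+L)\lambda+LB(\lambda+K\log^3\lambda)\big)=O\big(k\lambda+L(\lambda+k\log^3\lambda)\big),$$
as claimed.

**One epoch.** Fix a relevant epoch and measure frequencies within it. By (2), its second moment is at most $4kH^2$. So for any item, the other items in its bucket have expected second moment at most $KH^2/8$.

Let $x$ occur at least $H$ times. By Markov's inequality, the hypothesis of (a) holds in its bucket with probability at least $3/4$. Thus each row flags $x$ by its $H$-th occurrence with probability at least $3/64$.

Call $y$ *light* if $f_y<2^{-16}H$. Only $O(k)$ items are not light. By (b), the expected number of light items flagged by a row is at most
$$\sum_{y\text{ light}}\frac{f_y^2\,(f_y^2+KH^2/8)}{\lambda^2H^4}\le\frac{4kK}{\lambda^2}\le\frac{4k}\lambda .$$
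Hence a row flags $q$ or more light items with probability at most $4L/(C'\lambda)\le1/64$.

With probability $1-e^{-\Omega(L)}$, then, at least $L/64$ rows flag $x$ in time and flag fewer than $q$ light items. These rows cannot all exhaust their quotas. If they did, they would insert at least $qL/64\ge C'k/64$ distinct items that are not light, which is impossible for large $C'$. So $x$ is in the table once its $H$-th occurrence has been processed.

**Total error.** Each relevant epoch has at most $4k$ such items $x$. With probability at least $1-\delta/2$, the conclusion above holds for all of them in all relevant epochs.

In a relevant epoch, an item then has at most $H-1\le\eta R$ uncounted occurrences. A counter discarded at the start of the epoch is at most $2R/\sqrt{4k}=\eta R$. Before the first relevant epoch, every frequency is below $\varepsilon\|f\|_2/2$. The values of $R$ are distinct powers of two, so the total error is at most
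$$\varepsilon\|f\|_2/2+4\eta R_m\le\varepsilon\|f\|_2.\qquad\blacksquare$$

The rest of the paper proves Proposition 3.

## 4. The clock

**Lemma 4.** In $O(\lambda)$ bits one can maintain a nondecreasing integer $G_t$, with $G_0=0$, such that for every fixed $t$:

1. $\mathbb E\,G_t=O(\lambda^5)\,F_2(1..t)$;
2. with probability $1-O(\lambda^{-13})$, we have $F_2(u..t)\le G_t-G_u$ for all $1\le u<t$.

*Proof.* Let $d=\sqrt\lambda$. Take 4-wise independent sign vectors $\sigma^1,\dots,\sigma^d$ whose seeds are pairwise independent. Take independent uniform $g_1,\dots,g_d\in[d]$. This requires $O(\lambda)$ bits. Put $w=\sum_i g_i\sigma^i$. For every $v\ne0$,
$$\mathbb E\langle w,v\rangle^2\le\lambda^2\|v\|_2^2,\qquad\Pr\big[|\langle w,v\rangle|<\|v\|_2/4\big]=O(1/d).\tag{3}$$
The first bound is the triangle inequality in $L^2$. For the second, (1) and Chebyshev's inequality show that, with probability $1-O(1/d)$, some $i$ has $|\langle\sigma^i,v\rangle|\ge\|v\|_2/2$. Given everything but $g_i$, at most one value of $g_i$ then makes $|\langle w,v\rangle|<\|v\|_2/4$.

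Maintain the integer $Z_t=\langle w,f^{(t)}\rangle$. For each $0\le i\le\log(2\lambda N)$, keep an *anchor*, a multiple of $2^i$ that is initially 0. Whenever $Z_t$ is at distance at least $2^i$ from anchor $i$, move the anchor to a multiple of $2^i$ nearest to $Z_t$, and add $2^{11}4^i$ to $G$. After each update the anchor is at distance less than $2^i$ from $Z_t$. So it takes one bit to store, given $Z_t$.

If $|Z_t-Z_u|\ge2^{i+1}$, then anchor $i$ moves during $(u,t]$. Anchor 0 moves whenever $Z$ changes. Therefore
$$G_t-G_u\ge128\,(Z_t-Z_u)^2.\tag{4}$$

The moves of anchor $i$ end disjoint intervals, on each of which $Z$ changes by at least $2^{i-1}$. Each such interval is a union of $O(\lambda)$ dyadic intervals. By Cauchy–Schwarz, anchor $i$ contributes at most $O(\lambda)\sum_D Z(D)^2$ to $G_t$. Here $D$ ranges over the dyadic subintervals of $[1,t]$, and $Z(D)$ is the change of $Z$ on $D$. By (3), $\mathbb E\sum_DZ(D)^2=O(\lambda^3)F_2(1..t)$. Summing over the $O(\lambda)$ anchors proves part 1.

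Now let $G$ be the sum of 28 independent copies of this construction. By (3) and (4), for fixed $u<t$,
$$G_t-G_u\ge8F_2(u+1..t)\quad\text{with probability }1-O(\lambda^{-14}).$$
Apply this, for each of $O(\lambda)$ values of $i\ge0$, to the largest $u$ with $F_2(u+1..t)\ge2^i$. By monotonicity, every $u<t$ then satisfies
$$G_t-G_u\ge4F_2(u+1..t)\ge F_2(u..t).$$
The last step holds because adding one element to a nonempty stream at most doubles its $\ell_2$ norm. ∎

The *tick* of position $t$ is $\tau_t=H+\lfloor\lambda^3G_t/H\rfloor$. Call $t$ *regular* if
$$F_2(u..t)\le\lambda^{-3}H\,(\tau_t-\tau_u+1)\quad\text{for all }u<t.\tag{5}$$
By Lemma 4, each fixed position is regular with probability $1-O(\lambda^{-13})$.

## 5. The detector

For a large constant $C_0$, set
$$T=2^J=\lambda^{10}H,\qquad A=\lambda^{11},\qquad\gamma=2^{-14},\qquad s=\lceil C_0K\log A\rceil .$$
Then $J=O(\lambda)$.

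### Blocks

A *block* is a dyadic interval of ticks $W\subseteq[0,T)$. Its parent is denoted $W^+$. Its *birth tick* and its *window* are
$$b(W)=\min W+2|W|,\qquad\widehat W=[\min W,\ \min W+4|W|).$$
The *life* of a non-root block is the interval $[b(W),b(W^+))$. It has length $|W|$ or $2|W|$ and lies in $\widehat W$.

The blocks containing a given tick have consecutive, disjoint lives. If $W\subseteq W'$ then $\widehat W\subseteq\widehat{W'}$. Every tick lies in at most four windows of each length.

### Randomness

The following objects are independent of each other and of the clock.

* **Fingerprints.** A pairwise independent hash function $h:[n]\to[A^{25}]$.
* **Alarms.** For each item $y$ and each block of length $H$, choose one uniform tick $\theta$ in the block, and call $(y,\theta)$ an *alarm*. The choices are 3-wise independent. Each pair is an alarm with probability $1/H$. Given that one pair is an alarm, any other pair is an alarm with probability at most $1/H$, and any two others are both alarms with probability at most $1/H^2$.
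* **Fresh coins.** For a position $u$ and a tick $\theta\le\tau_u$, the coin $\zeta_{u,\theta}$ is 1 with probability $\min(1,64/(\tau_u-\theta+1))$, rounded up to a power of two. For a block $W$, the coin $\xi_{u,W}$ is 1 with probability $p_W=\min(1,A^3/|W|)$. These coins are fully independent. They are tossed only when needed and are not stored. The analysis regards all of them as defined.

### Memory

There are two *registers*: the **scout**, which finds candidates, and the **probe**, which counts them. A register is either empty or holds an item, a start tick, and the exact count of that item since the register was started. It starts with count 1. The scout has *patience* 16 and the probe has patience $A$.

There is also a set of **tokens** $(W,\phi,v)$. A token stands for an item with fingerprint $\phi$ and an alarm in $W$. Its *value* $v\le|W|$ is a multiple of $|W|/A^3$ and roughly counts that item's occurrences since the alarm.

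A token is in *class* $i$ if $2^{-i-1}<v/|W|\le2^{-i}$. To **prune** is to do the following: while some class has more than $s$ tokens, evict a token of that class with the shortest block.

A running probe belongs to one token. It is emptied if that token is replaced or removed.

### Operation

Before processing position $u$, the detector advances one tick at a time to $\tau_u$, performing the tick step at each new tick. It then performs the element step. It halts for good on reaching tick $2T$.

**Tick step at tick $\tau$.**

* **T1.** Empty each register for which $\tau-\text{start}>\text{patience}\cdot\text{count}$. We say that it *times out*.
* **T2.** Replace each token $(W,\phi,v)$ having $b(W^+)=\tau$ by $(W^+,\phi,v')$, where $v'$ is $v$ rounded down to a multiple of $|W^+|/A^3$.
* **T3.** Suppose the scout holds $y$. Create the token $(W,h(y),|W|/8)$ for every block $W$ with $b(W)=\tau$ such that $y$ has an alarm in $W$, the scout's start is at least $\min W$, and its count is at least $|W|/8$.
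* **T4.** Among tokens with the same block and fingerprint, keep one of largest value. Delete all tokens with $v\le|W|/A$. Prune.

**Element step for $y=a_u$.**

* **E1.** Increment each register that holds $y$.
* **E2.** If the scout is empty and $\zeta_{u,\theta}=1$ for some alarm $(y,\theta)$ with $\theta\le\tau_u$, start the scout on $y$. If the scout now holds $y$ with count at least $\gamma H$, flag $y$.
* **E3.** Go through the tokens $(W,h(y),v)$ for which $y$ has an alarm in $W$, in a fixed order. For each, toss $\xi_{u,W}$. If it is 1 and the probe is empty, start the probe on $y$ for this token.

As soon as the count of a probe for $(W,\phi,v)$ is at least $|W|/A^5$, the probe *completes*. This may happen immediately after it starts. On completion, empty the probe and give the token a *credit* of $1/p_W$ by setting $v\leftarrow\min(|W|,v+1/p_W)$. Flag $y$ if now $v\ge\gamma H$, and then prune.

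### Space

The clock, seeds and registers take $O(\lambda)$ bits. After T4 there are $\log A$ classes, so at most
$$S=s\log A=O(K\log^2\lambda)$$
tokens survive pruning. A token exists only during the life of its block. Given the current tick, the block is therefore determined by its length and its index modulo 8. So a token takes $O(\log\lambda)$ bits.

Step T3 adds only $O(\log\lambda)$ tokens. Indeed, the blocks born at $\tau$ are disjoint, and all but $O(\log\lambda)$ of them lie in $[\tau-H,\tau)$, which contains at most two alarms of $y$. The total space is $O(\lambda+K\log^3\lambda)$.

### Histories of tokens

We regard T2 as continuing the same token. A token's *origin* is an alarm $(y,\theta)$ that justified its creation in T3. Its *contributors* are this item $y$ and the items whose probes completed for it. It is *pure* if it has only one contributor. We use three properties.

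* **(P1)** The current tick and the origin $(y,\theta)$ determine the token's fingerprint and block. The block is the one containing $\theta$ whose life contains the tick. So distinct tokens have distinct origins whenever we prune.
* **(P2)** An item that contributes while the block is $W$ has the token's fingerprint, has an alarm in $W$, and has already occurred at least $|W|/A^5$ times in $\widehat W$.
* **(P3)** If a token has block $W$ and value above $|W|/A$, then its latest contributor has an alarm in $W$ and has already occurred at least $|W|/A^6$ times in $\widehat W$.

The first two are immediate. For (P3), let $W_0\subseteq W$ be the block at the latest contribution. The value is at most $|W_0|$, so $|W_0|>|W|/A$. Now apply (P2).

Finally, let $X_{y,W}=\sum_u\xi_{u,W}/p_W$, summed over the occurrences $u$ of $y$ in the life of $W$. This bounds the credit that $y$ gives to a token with block $W$. Given the clock, its mean is the number of those occurrences.

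## 6. Proof of Proposition 3(b)

Fix the clock, and let $f_y<2^{-16}H=\gamma H/4$. The scout cannot flag $y$.

Call a block *long* if $|W|\ge\gamma H/2$, and an item *large* if its frequency is at least $\gamma H/(2A^5)$. By (P2), every contributor at a long block is large. A flag requires value at least $\gamma H$, and hence a long block. So we may assume that $y$ is large.

There are $O(A^{10})F_2/H^2$ large items. The probability that another one has fingerprint $h(y)$ is $O(A^{-15})F_2/H^2$.

If $p_W=1$ then $X_{y,W}$ is deterministic. Otherwise its summands are at most $T/A^3=H/\lambda^{23}$, and its mean is at most $H$. Bernstein's inequality gives
$$\Pr\big[X_{y,W}>\mathbb EX_{y,W}+H/\lambda^2\big]\le e^{-\Omega(\lambda^{19})}.$$
There are only $O(\lambda^{10})$ long blocks.

Suppose there is no such collision, and no such deviation at a long block. Consider a token with fingerprint $h(y)$. When it first has a long block, its value is at most $\gamma H/2$, because it was either promoted from a block that is not long or created by $y$. All later credits come from $y$, during disjoint lives. Its value therefore stays at most
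$$\gamma H/2+f_y+JH/\lambda^2<\gamma H,$$
and $y$ is not flagged.

Since $y$ is large, $F_2/H^2\ge f_y^2/H^2=\Omega(A^{-10})$. The total failure probability is thus $O(A^{-5})f_y^2F_2/H^4$, which proves (b). ∎

## 7. Proof of Proposition 3(a)

Cut the stream at the $H$-th occurrence of $x$, so that $f_x=H$ and $F_2\le KH^2$. For the analysis, let the ticks continue to $2T$ with no further elements. This creates no flags.

By Lemma 4, the tick of the last element has expectation $O(\lambda^9H)$. By Markov's inequality, with probability $1-O(1/\lambda)$:

* every element has tick less than $T$;
* at most $H/(\lambda A)$ occurrences of $x$ are irregular.

**Fix such a clock.** For an interval $I$ of ticks, write $f_y(I)$ and $F_2(I)$ for the frequency and the second moment of the elements with ticks in $I$.

We will find $\Omega(H)$ ticks $\theta$ such that, given an alarm $(x,\theta)$, the item $x$ is flagged with probability at least $0.9$.

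### 7.1 Three counting lemmas

**Lemma 5 (covering).** Let $\alpha>0$.

1. Let $\Psi\ge0$ be a function on intervals whose sum over any disjoint family is at most $M$. The intervals with $\Psi(I)\ge\alpha|I|$ cover at most $2M/\alpha$ ticks.
2. Let $E$ be a finite set of ticks. The intervals $I\subseteq E$ with $f_x(I)\le\alpha|I|$ cover at most $2\alpha|E|$ occurrences of $x$.

*Proof.* It suffices to treat finite families. Take a minimal subfamily with the same union and sort it by left endpoint. Its odd-numbered members are pairwise disjoint, and so are its even-numbered members. Sum the assumed inequality over each half. ∎

**Lemma 6 (time-outs).** Let $I=[b,b')$. Imagine starting a separate register of patience $\alpha$ at every occurrence of $x$ in $I$. At most $|I|/\alpha$ of these registers time out by tick $b'$.

*Proof.* Take the earliest occurrence $u$ whose register does, say at tick $\tau$. From $u$ onwards, fewer than $(\tau-\tau_u)/\alpha$ occurrences of $x$ have tick below $\tau$. Charge them to $[\tau_u,\tau)$, and repeat with the occurrences of tick at least $\tau$. The charged intervals are disjoint subsets of $I$. ∎

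Let $\mathrm{cnt}(u,t)$ be the number of occurrences of $a_u$ in positions $u,\dots,t$. Call $u<t$ *$\alpha$-alive at $t$* if $\tau_t-\tau_u\le\alpha\,\mathrm{cnt}(u,t)$. This is necessary for a register of patience $\alpha$ started at $u$ to be running at $t$.

**Lemma 7.** If $t$ is regular and $\alpha\ge1$, then $O(\alpha H/\lambda^2)$ positions are $\alpha$-alive at $t$.

*Proof.* Group these positions by the $i$ for which $2^i\le\tau_t-\tau_u+1<2^{i+1}$. There are $O(\lambda)$ groups. Each member of group $i$ has $\mathrm{cnt}(u,t)\ge2^i/(2\alpha)$. If $u_0$ is the first member, these counts sum to at most $F_2(u_0..t)$, which is at most $2^{i+1}H/\lambda^3$ by (5). So each group has at most $4\alpha H/\lambda^3$ members. ∎

### 7.2 Good ticks

Let $c_1\le\dots\le c_H$ be the ticks of the occurrences of $x$. For $r=1,\dots,H$ in turn, let $\theta_r$ be the largest integer that is at most $c_r$ and has not yet been chosen. These ticks are distinct, and they lie in $[0,T)$ because $c_r\ge H$.

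Every tick in $(\theta_r,c_r]$ was taken by an earlier occurrence, whose own tick also lies in $(\theta_r,c_r]$. Hence
$$f_x([\theta_r,c_r])\ge c_r-\theta_r+1.\tag{6}$$

For a given $r$, write $\theta=\theta_r$. For $0\le j\le J$, let $W_j$ be the block of length $2^j$ containing $\theta$, and put
$$b_j=b(W_j),\qquad I_j=[\theta,b_j),\qquad\nu_j=f_x(I_j).$$
Then $2^j<|I_j|\le2^{j+1}$ and $b_J=2T$. Let $j_0$ be least with $c_r<b_{j_0}$. By (6) and minimality,
$$\nu_{j_0}>2^{j_0}/2.\tag{7}$$
In particular, $j_0<J$.

**Measuring the competition.** Call a pair $(y,\theta')$ *ripe* if some block $W\ni\theta'$ has $f_y(\widehat W)\ge|W|/8$. Every origin is ripe. By Lemma 5(1), each item $y$ belongs to at most $64f_y$ ripe pairs.

Summing over non-root blocks, put
$$V(y,\theta')=f_y+\sum_{W\ni\theta'}X_{y,W}.$$
This depends only on the coins $\xi$ and has mean at most $2f_y$. A pure token with origin $(y,\theta')$ has value at most $V(y,\theta')$.

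For a class $i$ and an integer $\omega$, define the deterministic quantity
$$\mu_i(\omega)=\frac1H\sum_{(y,\theta')\text{ ripe}}\Pr\big[\,|\omega-\theta'|\le2^{i+4}V(y,\theta')\,\big].$$
It will bound the expected number of class-$i$ competitors near $\omega$. We have
$$\sum_\omega\mu_i(\omega)\le\frac1H\sum_y64f_y\,(2^{i+6}f_y+1)=O(2^iKH).\tag{8}$$

The factor $2^i$ will cancel, because $x$ competes in class $i$ only where its own density is $O(2^{-i})$. Let $I_{r,i}$ be the first of $I_{j_0},\dots,I_J$ that satisfies $f_x(I)\le2^{-i}|I|/\gamma$. Let $\rho_{r,i}$ be the minimum of $\mu_i$ on $I_{r,i}$, or 0 if there is no such interval.

Since $c_r\in I_{r,i}$, Lemma 5(2) gives, for every $\beta>0$,
$$\#\{r:\rho_{r,i}>\beta\}\le2^{1-i}\gamma^{-1}\,\#\{\omega:\mu_i(\omega)>\beta\}.$$
Integrating over $\beta$ and using (8), we obtain
$$\sum_r\rho_{r,i}=O(KH).\tag{9}$$

Call $r$ **good** if $r\le\lceil H/2\rceil$ and the following hold.

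* **(G1)** $\nu_j\le2^{j+9}$ for all $j$.
* **(G2)** $\nu_j\ge2^j/(400\lambda^{10})$ for all $j\ge j_0$.
* **(G3)** Every interval $I\ni\theta$ has $F_2(I)\le200KH|I|$.
* **(G4)** Every interval $I\ni\theta$ contains at most $|I|/A$ irregular occurrences of $x$.
* **(G5)** $\sum_{0\le i<\log A}\rho_{r,i}\le s/100$.

Each condition fails for at most $H/100$ indices:

* For (G1), (G3) and (G4), the $\theta_r$ are distinct, so Lemma 5(1) gives the bounds $H/128$, $H/100$ and $2H/\lambda$.
* For (G2), a violating interval contains $c_r$. Lemma 5(2) with $E=[0,2T)$ gives $H/100$.
* For (G5), use (9) and Markov's inequality, with $C_0$ large.

So at least $0.45H$ indices are good.

### 7.3 Four likely events

**Fix a good $r$ and condition on $(x,\theta)$ being an alarm.** All probabilities in this subsection are conditional.

**Lemma 8 (creation).** With probability at least $1-e^{-4}-O(1/\lambda)$, a scout holding $x$ creates the token $(W_{j_0},h(x),2^{j_0}/8)$ at tick $b_{j_0}$.

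*Proof.* Call an occurrence of $x$ in $I_{j_0}$ *useful* if it is regular and a scout started there would survive through tick $b_{j_0}$ with count at least $2^{j_0}/8$. By (G4), at most $2^{j_0+1}/A$ occurrences are irregular. By Lemma 6, at most $2^{j_0}/8$ would time out. At most $2^{j_0}/8$ come too late to reach the required count. By (7), at least $2^{j_0}/8$ are useful.

Each useful $t$ has $\zeta_{t,\theta}=1$ with probability at least $\min(1,32/2^{j_0})$. So this happens for some useful $t$ with probability at least $1-e^{-4}$. Take the first such $t$.

Suppose the scout is occupied at $t$ because of an alarm other than $(x,\theta)$. Then some $u$ that is 16-alive at $t$ has $\zeta_{u,\theta'}=1$ for an alarm $(a_u,\theta')\ne(x,\theta)$. These coins are different from those that determine $t$. By Lemma 7, the probability of this event is at most
$$O(H/\lambda^2)\cdot\frac1H\sum_{d=0}^{T}\frac{128}{d+1}=O(1/\lambda).$$

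Otherwise, the scout either starts at $t$ or already holds $x$ with start at least $\theta$. In the second case, its age at $\tau_t$ is at most 16 times its count before $t$. It therefore survives whenever a scout started at $t$ would. In both cases T3 creates the token. ∎

**Lemma 9 (credits).** With probability $1-O(\lambda^4/A)$, the following holds for all $j_0\le j<J$. If a token with block $W_j$ and fingerprint $h(x)$ is present throughout $[b_j,b_{j+1})$, then its credits from $x$ in this interval total at least
$$\nu_{j+1}-\nu_j-9\cdot2^j/A.$$

*Proof.* We first show that the probe is rarely busy. Let $t$ be a regular occurrence of $x$. Let $\mathcal B_{t,j}$ be the event that $\xi_{t,W_j}$ is tossed while the probe is occupied. We claim that
$$\Pr[\mathcal B_{t,j}]=O(\lambda^3/A^2).\tag{10}$$

The occupying probe must have been started by a coin $\xi_{u,W}=1$ such that:

* $\tau_t\in\widehat W$;
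* $\mathrm{cnt}(u,t)<|W|/A^5$;
* $u=t$, or $u$ is $A$-alive at $t$.

Whether a coin is tossed is decided before its value is seen. So $\Pr[\mathcal B_{t,j}]$ is at most the sum of $p_W\Pr[\xi_{u,W}\text{ is tossed}]$ over these pairs $(u,W)$.

Fix one of the $O(\lambda)$ possible blocks $W$. Let $D$ be the set of items with at least $|W|/A^6$ occurrences in $\widehat W$ up to position $t$. By (5), this part of the stream has second moment at most $4H|W|$. Hence $|D|\le4A^{12}H/|W|$.

Call $y\ne x$ *shadowed* if some $z\in D\setminus\{y\}$ has $h(z)=h(y)$ and both $y$ and $z$ have alarms in $W$. This has probability at most
$$A^{-25}\,\frac{|W|}H\Big(1+|D|\frac{|W|}H\Big)\le5A^{-13}\frac{|W|}H,$$
where the term 1 accounts for $z=x$. By Lemma 7, at most $AH$ positions are $A$-alive. So shadowed items contribute at most $5A^{-9}$ to the sum.

Now suppose a coin for $W$ is tossed at an unshadowed item $y\ne x$. By (P3), $y$ is itself the token's latest contributor, so $y\in D$. Two such items cannot share a fingerprint, since they would shadow each other. All tokens with block $W$ appear at the single tick $b(W)$, and at most $S$ survive that tick step. So there are at most $S$ such items.

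Each of these items, and also $x$, has fewer than $|W|/A^5$ admissible positions $u$. Together they contribute at most $(S+1)p_W|W|/A^5\le(S+1)/A^2$. Since $S=O(\lambda^2)$, summing over $W$ proves (10).

Next, let $U_j$ be the set of regular occurrences of $x$ in $[b_j,b_{j+1})$ from which a probe for $W_j$ would complete before tick $b_{j+1}$. By (G4), at most $4\cdot2^j/A$ occurrences in this interval are irregular. By Lemma 6, at most $2\cdot2^j/A$ would time out. At most $2^j/A^5$ come too late. With (G1), this gives
$$\nu_{j+1}-\nu_j-7\cdot2^j/A\le|U_j|\le2^{j+10}.$$

If the token is present throughout, its credits from $x$ total at least $Y_j-Y'_j$, where
$$Y_j=\sum_{t\in U_j}\frac{\xi_{t,W_j}}{p_{W_j}},\qquad Y'_j=\sum_{t\in U_j}\frac{\xi_{t,W_j}}{p_{W_j}}\mathbf 1[\mathcal B_{t,j}].$$
The variable $Y_j$ has mean $|U_j|$ and variance $O(4^j/A^3)$. So $Y_j\ge|U_j|-2^j/A$ except with probability $O(1/A)$.

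The event $\mathcal B_{t,j}$ is independent of $\xi_{t,W_j}$. By (10), $\mathbb EY'_j=O(2^j\lambda^3/A^2)$. So $Y'_j\le2^j/A$ except with probability $O(\lambda^3/A)$. A union bound over $j$ finishes the proof. ∎

Call a block $W'$ *near* if its window contains a tick within distance $4|W'|$ of $\theta$.

**Lemma 10 (purity).** With probability $1-O(\lambda^4/A)$, at all times, every token with a near block $W'$ and value above $|W'|/A$ is pure.

*Proof.* There are $O(\lambda)$ near blocks. By (G3), each satisfies $F_2(\widehat{W'})=O(KH|W'|)$. For any block $W$, let
$$D(W)=\{z:f_z(\widehat W)\ge|W|/A^6\},\qquad\text{so that}\qquad|D(W)|\le A^{12}F_2(\widehat W)/|W|^2.$$

Suppose such a token is not pure. Let $z$ be its latest contributor, and let $z'$ be its latest contributor other than $z$. The contribution following the last one by $z'$ is made by $z$, at some block $W\subseteq W'$. Apply (P3) at the present moment, and also just before that contribution. We find that $z\in D(W')$ and $z'\in D(W)$, that $h(z)=h(z')$, and that both items have alarms in $W$.

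Fix $W'$. The probability that such a witness exists without using the alarm $(x,\theta)$ is at most
$$\sum_{W\subseteq W'}\frac{|D(W')|\,|D(W)|\,|W|^2}{A^{25}H^2}\le\frac{F_2(\widehat{W'})}{A\,H^2|W'|^2}\sum_{W\subseteq W'}F_2(\widehat W)=O(\lambda K^2/A).$$
Here we used that the windows of each length split into four disjoint families inside $\widehat{W'}$.

A witness that uses $(x,\theta)$ has $\theta\in W$, so $W$ is near too. For each of these $O(\lambda)$ blocks, the probability is at most
$$\big(|D(W)|+|D(W')|\big)\frac{|W|}{A^{25}H}=O(KA^{-13}).$$
Sum over $W'$ and use $K\le\lambda$. ∎

Whenever $I_{r,i}$ exists, let $\omega_i$ be a point of it that minimizes $\mu_i$.

**Lemma 11 (few competitors).** With probability at least $0.99$, for every such $i$, fewer than $s$ ripe alarms $(y,\theta')\ne(x,\theta)$ satisfy $|\omega_i-\theta'|\le2^{i+4}V(y,\theta')$.

*Proof.* The alarms are independent of $V$, so the expected number of such alarms is at most $\mu_i(\omega_i)=\rho_{r,i}$. Apply Markov's inequality and (G5). ∎

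### 7.4 The token survives

With conditional probability at least $0.9$, the conclusions of Lemmas 8–11 all hold. We show that $x$ is then flagged.

Let $\kappa_j\ge0$ be the total credit given by $x$ at block $W_j$. Define
$$v_{j_0}=2^{j_0}/8,\qquad v_{j+1}=\min(2^j,\ v_j+\kappa_j)-2^{j+1}/A^3 .$$
We prove two statements by induction on $j\ge j_0$. First,
$$v_j\ge2^{-12}\nu_j-10\cdot2^j/A.\tag{11}$$
Second, if $j<J$, a token with block $W_j$, fingerprint $h(x)$ and value at least $v_j$ is present throughout $[b_j,b_{j+1})$.

By (G2), $2^j/A\le400\nu_j/\lambda$. So (11) implies
$$v_j\ge2\gamma\nu_j>2^j/A.\tag{12}$$

*The token appears.* For $j=j_0$, Lemma 8 supplies the token and (G1) gives (11).

Suppose both statements hold for $j$. Credits from other items only increase the value, and T4 keeps the larger of two duplicates. So, if $j+1<J$, a token with block $W_{j+1}$ and value at least $v_{j+1}$ appears at tick $b_{j+1}$. By Lemma 9,
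$$v_j+\kappa_j\ge2^{-12}\nu_{j+1}-19\cdot2^j/A.$$
By (G1), $2^j\ge2^{-12}\nu_{j+1}$. The rounding term is at most $2^j/A$. Hence (11) holds for $j+1$.

*The token stays.* By (12), it is not deleted for having a small value. Suppose it is evicted from class $i$ at a tick $\tau\in[b_j,b_{j+1})$. Then $2\gamma\nu_j\le2^{j-i}$, so $I_{r,i}$ exists and is contained in $I_j$. Both $\theta$ and $\omega_i$ are therefore within $4\cdot2^j$ of $\tau$.

By the pruning rule, class $i$ holds $s$ other tokens whose blocks $W'$ have length at least $2^j$. Their windows contain $\tau$, so these blocks are near. By Lemma 10, the tokens are pure. By (P1), their origins $(y,\theta')$ are distinct ripe alarms, all different from $(x,\theta)$.

Each of these tokens has value above $2^{-i-1}|W'|$, so $V(y,\theta')>2^{-i-1}|W'|$. Consequently
$$|\omega_i-\theta'|\le|\omega_i-\tau|+|\tau-\theta'|\le8|W'|\le2^{i+4}V(y,\theta').$$
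This contradicts Lemma 11 and completes the induction.

*The item is flagged.* Since $r\le\lceil H/2\rceil$, we have $\nu_J\ge H/2$. By (12), $v_J\ge\gamma H$.

If $v_{j_0}\ge\gamma H$, then the scout's count reached $\gamma H$ and it flagged $x$. Otherwise, choose $j$ with $v_j<\gamma H\le v_{j+1}$. Then $\kappa_j>0$. When the last probe of $x$ for $W_j$ completes, the token's value is at least $\min(2^j,v_j+\kappa_j)\ge\gamma H$, and $x$ is flagged.

### 7.5 Removing the conditioning

Let $Q$ be the number of good $r$ for which $(x,\theta_r)$ is an alarm, and let $\mathcal F$ be the event that $x$ is flagged. We have shown that
$$\mathbb E[Q\,\mathbf 1_{\mathcal F}]\ge0.45H\cdot\frac1H\cdot0.9\ge0.4 .$$
Two distinct pairs are both alarms with probability at most $H^{-2}$, so $\mathbb EQ^2\le2$. By Cauchy–Schwarz, $\Pr[\mathcal F]\ge0.08$.

The clock has the properties we fixed with probability $1-O(1/\lambda)$. So $x$ is flagged with probability at least $1/16$. This proves Proposition 3, and with it Theorem 1. ∎
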